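# Centralizers of accessible partially hyperbolic diffeomorphisms in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the $C^1$ centralizers of all accessible partially hyperbolic $C^{1+\alpha}$ diffeomorphisms of closed 3-manifolds. The centralizer is virtually trivial unless an iterate embeds in an Anosov flow or, on a finite cover, is a circle extension of an Anosov map. We assume no invariant volume, transitivity or dynamical coherence, and nothing about the homotopy class. Combined with recent accessibility theorems, this extends the Barthelmé–Gogolev dichotomy from discretized Anosov flows to every volume-preserving partially hyperbolic diffeomorphism of a 3-manifold whose fundamental group is not virtually solvable.

## 1. Introduction

Throughout, $M$ is a closed connected smooth Riemannian 3-manifold. A diffeomorphism $f$ is *partially hyperbolic* if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into line bundles and an $n\ge1$ such that
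$$\|Df^nv^s\|<\min\{1,\|Df^nv^c\|\},\qquad \max\{1,\|Df^nv^c\|\}<\|Df^nv^u\|$$
for all $x$ and all unit vectors $v^*\in E^*(x)$. The bundles $E^s,E^u$ integrate uniquely to foliations $W^s,W^u$. The map is *accessible* if any two points are joined by a finite concatenation of arcs in leaves of these foliations.

Let $Z(f)$ be the group of $C^1$ diffeomorphisms commuting with $f$, with the $C^1$ topology. Let $Z^\infty(f)$ be its subgroup of $C^\infty$ elements. A centralizer is *virtually trivial* if $\langle f\rangle=\{f^n:n\in\mathbb Z\}$ has finite index in it.

### Previous results

For $C^\infty$ partially hyperbolic diffeomorphisms the following was known.

* Damjanović, Wilkinson and Xu [DWX1] treated volume-preserving perturbations of time-one maps of certain geodesic flows in negative curvature. Such a map has virtually trivial centralizer or embeds in a smooth flow.
* Barthelmé and Gogolev [BG] proved this dichotomy for volume-preserving *discretized Anosov flows* on 3-manifolds with $\pi_1(M)$ not virtually solvable. These are the partially hyperbolic maps $x\mapsto\varphi^{h(x)}(x)$, where $\varphi$ is a topological Anosov flow. They deduced it, up to an iterate, for volume-preserving maps homotopic to the identity on Seifert manifolds, and for volume-preserving dynamically coherent maps on hyperbolic manifolds.
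* Wang [Wa, Theorems 3.3 and 3.4] removed volume preservation from the results of [DWX1] and [BG] on discretized Anosov flows.
* On nilmanifolds other than $\mathbb T^3$, the group $Z^\infty(f)$ is virtually trivial or virtually $\mathbb Z\times S^1$ [DWX2].
* If $f$ is homotopic to a hyperbolic automorphism of $\mathbb T^3$, then $Z^\infty(f)$ is virtually trivial or $f$ is smoothly conjugate to that automorphism (Gan, Shi, Xu and Zhang [GSXZ]).

Each of these results concerns maps with an invariant center foliation of a prescribed type. They do not cover the anomalous examples of [BGP, BGHP], which have no iterate homotopic to the identity and can be dynamically incoherent. To my knowledge, the centralizers of those examples had not been determined.

### New results

**Theorem A.** *Let $f$ be an accessible partially hyperbolic $C^{1+\alpha}$ diffeomorphism of $M$, with $\alpha>0$. Then $Z(f)$ is a Lie group of dimension at most one, and $Z(f)/\langle f\rangle$ is compact. Exactly one of the following holds.*

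* **(a)** *$Z(f)$ is virtually trivial.*
* **(b)** *$Z(f)$ has a finite-index subgroup isomorphic to $\mathbb R$. This subgroup is an Anosov flow $\psi^t$, and $f^k=\psi^1$ for some $k\ge1$.*
* **(c)** *$Z(f)$ has a finite-index subgroup $\langle f\rangle\times S^1$. The circle action lifts to a cover of degree at most four and makes it a principal circle bundle over $\mathbb T^2$. An iterate of $f$ lifts to a bundle automorphism covering an Anosov diffeomorphism.*

*In cases (b) and (c) the action of $\mathbb R$ or $S^1$ is $C^1$ and its orbits are tangent to $E^c$. If moreover $f$ is $C^\infty$, then this action is $C^\infty$ and $Z(f)=Z^\infty(f)$.*

The proof uses no classification of partially hyperbolic diffeomorphisms. Such results enter only afterwards, to verify accessibility. Collapsed Anosov flows, which appear below, were introduced in [BFP]. They include the discretized Anosov flows and the anomalous examples above.

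**Corollary B.** *Suppose $\pi_1(M)$ is not virtually solvable, and let $f$ be a $C^\infty$ partially hyperbolic diffeomorphism of $M$. Assume any one of the following:*

1. *$f$ preserves a volume or, more generally, is chain transitive;*
2. *an iterate of $f$ is a collapsed Anosov flow;*
3. *$M$ is hyperbolic.*

*Then either $Z(f)$ is virtually trivial, or $Z(f)$ is virtually $\mathbb R$ and some $f^k$, $k\geq1$, is the time-one map of a $C^\infty$ Anosov flow. If $f$ is a discretized Anosov flow, one can take $k=1$. If no positive iterate of $f$ is homotopic to the identity, then $Z(f)$ is virtually trivial.*

Case 1 removes the hypothesis "discretized Anosov flow" from the main theorem of [BG]. Case 3 removes both volume preservation and dynamical coherence from their theorem on hyperbolic manifolds.

**Corollary C.** *Let $f$ be a $C^\infty$ partially hyperbolic diffeomorphism of $M$ with no closed immersed surface tangent to $E^s\oplus E^u$. Assume that $f$ is chain transitive or that $\pi_1(M)$ is virtually solvable. Then $Z^\infty(f)$ is virtually $\mathbb Z$, $\mathbb R$, $\mathbb Z\times S^1$ or $\mathbb Z^2$. The last case occurs exactly when $f$ is smoothly conjugate to a hyperbolic automorphism of $\mathbb T^3$.*

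**Corollary D.** *For every $M$, the $C^\infty$ partially hyperbolic diffeomorphisms contain a $C^\infty$-open and dense subset on which $Z(f)$ is virtually trivial.*

Accessibility cannot be dropped from Theorem A, as the $\mathbb Z^2$ case shows. The hypothesis on surfaces cannot be dropped from Corollary C: if $A$ is a hyperbolic automorphism of $\mathbb T^2$, the centralizer of $A\times\mathrm{id}_{S^1}$ contains $\mathrm{Diff}^\infty(S^1)$.

Theorem A and Corollary D rest only on published results. Corollaries B and C also use the preprints [FP3, FU]. A classification without chain transitivity is announced in [FP3]. It would make hypotheses 1–3 of Corollary B unnecessary, but we do not use it.

### Method

The proofs in [DWX1, BG, Wa] study separately the symmetries fixing every center leaf and the induced action on the space of center leaves. We instead estimate the derivative of an arbitrary $g\in Z(f)$.

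The key step is Proposition 3. Upper bounds for $Dg$ on $E^s$ and $E^u$ at a single point give upper and lower bounds for all of $Dg$ everywhere. Composing with a power of $f$ normalizes the unstable derivative at a point. The proposition then applies either to the resulting map or to its inverse, and compactness of $Z(f)/\langle f\rangle$ follows.

Several tools are borrowed. The products $\Delta$ below are those of Katok–Kononenko [KK] and Wilkinson [Wi]. The length $\ell$ is the nonstationary linearization of Katok–Lewis [KL]. Accessibility is used to obtain Lie groups of center-fixing symmetries in [DWX2, Wa]. The use of holonomies and Journé's theorem in Section 5 follows [AVW, DWX1].

## 2. Transport along strong leaves

In Sections 2–5, $f$ is as in Theorem A. The symbol $*$ ranges over $\{s,c,u\}$, and $\sigma$ over $\{s,u\}$. We use the standard fact that the bundles $E^*$ are Hölder continuous when $f$ is $C^{1+\alpha}$.

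If $g\in Z(f)$, then $Dg$ carries the splitting to another dominated splitting for $f$ into three line bundles. Such a splitting is unique, so $Dg$ preserves each $E^*$. Put
$$J^*_g(x)=\|Dg|_{E^*(x)}\|,\qquad\text{so that}\qquad J^*_{gh}(x)=J^*_g(hx)\,J^*_h(x).$$
Fix $C_0\ge1$ and $0<\lambda<1$ with $J^s_{f^n}\le C_0\lambda^n$ and $J^u_{f^{-n}}\le C_0\lambda^n$ for all $n\ge0$.

Let $S^\sigma$ be the set of unit vectors of $E^\sigma$, a compact double cover of $M$. For $v\in S^\sigma$, let $\gamma_v:\mathbb R\to M$ be the unit-speed parametrization of a leaf of $W^\sigma$ with $\gamma_v'(0)=v$. By unique integrability, $\gamma_v(t)$ is continuous in $(v,t)$.

A *$\sigma$-leg* is an arc $\gamma=\gamma_v|_{[0,t]}$ with $t\ge0$, and its length is $|\gamma|=t$. We topologize legs by the parameters $(v,t)$. The legs of length at most $L$ then form a compact space. Every $g\in Z(f)$ sends a $\sigma$-leg $\gamma$, after reparametrization, to a $\sigma$-leg $g\gamma$.

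For a leg $\gamma$ from $x$ to $y$ define
$$\Delta^*(\gamma)=\lim_{n\to\infty}\frac{J^*_{f^{\pm n}}(y)}{J^*_{f^{\pm n}}(x)},$$
with the sign $+$ for stable legs and $-$ for unstable legs. For a stable leg,
$$\log\Delta^*(\gamma)=\sum_{n\ge0}\big(\log J^*_f(f^ny)-\log J^*_f(f^nx)\big).$$
The function $\log J_f^*$ is Hölder and $d(f^nx,f^ny)\le C_0\lambda^n|\gamma|$. So the series converges uniformly on legs of bounded length. The same holds for unstable legs, using $f^{-1}$. Hence $\Delta^*$ is continuous, and for each $L$ there is $D(L)\ge1$ with
$$D(L)^{-1}\le\Delta^*(\gamma)\le D(L)\qquad\text{whenever }|\gamma|\le L.$$

The *affine length* of a $\sigma$-leg is
$$\ell(\gamma)=\int_0^{|\gamma|}\Delta^\sigma(\gamma|_{[0,t]})\,dt.$$

**Lemma 1.** *Let $g\in Z(f)$, and let $\gamma$ be a $\sigma$-leg from $x$ to $y$. Then*
$$J^*_g(y)\,\Delta^*(g\gamma)=J^*_g(x)\,\Delta^*(\gamma),\tag{1}$$
$$\ell(g\gamma)=J^\sigma_g(x)\,\ell(\gamma).\tag{2}$$
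*Moreover, for every $R>0$ there is $L(R)$ such that every leg satisfies*
$$\ell(\gamma)\le R\ \Longrightarrow\ |\gamma|\le L(R).\tag{3}$$

*Proof.* We treat stable legs. For unstable legs replace $f$ by $f^{-1}$.

Since $f^ng=gf^n$,
$$\frac{J^*_{f^n}(gy)}{J^*_{f^n}(gx)}\cdot\frac{J^*_g(y)}{J^*_g(x)}=\frac{J^*_g(f^ny)}{J^*_g(f^nx)}\cdot\frac{J^*_{f^n}(y)}{J^*_{f^n}(x)}.$$
The first factor on the right tends to $1$, because $\log J^*_g$ is uniformly continuous. This gives (1).

By a change of variables and (1),
$$\ell(g\gamma)=\int_0^{|\gamma|}\Delta^s\big(g(\gamma|_{[0,t]})\big)\,J^s_g(\gamma(t))\,dt=J^s_g(x)\,\ell(\gamma).$$

For (3), note that a leg of length at least $1$ has affine length at least $1/D(1)$. Choose $n$ with $C_0\lambda^nR<1/D(1)$. If $\ell(\gamma)\le R$, then (2) applied to $f^n$ gives $\ell(f^n\gamma)<1/D(1)$. Thus $|f^n\gamma|<1$, and so $|\gamma|\le\max\|Df^{-n}\|$. ∎

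The next lemma is well known; compare [Wi].

**Lemma 2.** *There is $N$ such that any two points of $M$ are joined by a path of $N$ legs, each of length at most $1$.*

*Proof.* Fix $x_0$. Let $A_n$ be the set of endpoints of paths from $x_0$ made of $n$ legs of length at most $1$. Legs of length zero are allowed, so the $A_n$ increase. They are compact, and they cover $M$ by accessibility. By Baire's theorem some $A_n$ has nonempty interior.

Suppose $x\in\operatorname{int}A_n$ and $y$ is joined to $x$ by a leg of length at most $1$. Then $y\in\operatorname{int}A_{n+1}$, by continuity of $\gamma_v(t)$ in $v$. Accessibility now gives $M=\bigcup_n\operatorname{int}A_n$. By compactness $M=A_n$ for some $n$. Take $N=2n$. ∎

## 3. Compactness modulo the iterates

For $C\ge1$ let
$$K_C=\{g\in Z(f):\ C^{-1}\le J^*_g(y)\le C\text{ for all }y\in M\text{ and }*=s,c,u\}.$$
This set is invariant under $g\mapsto g^{-1}$.

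**Proposition 3.** *For every $C\ge1$ there is $C'$ with the following property. If $g\in Z(f)$ satisfies $J^s_g(x)\le C$ and $J^u_g(x)\le C$ at some point $x$, then $g\in K_{C'}$.*

*Proof.* All constants below depend only on $f$ and $C$.

*Step 1: bounded oscillation.* Let $\gamma$ be a leg from $p$ to $q$ with $|\gamma|\le1$, and suppose $J^s_g(p),J^u_g(p)\le A$. By (2), $\ell(g\gamma)\le AD(1)$. By (3), $|g\gamma|\le L(AD(1))$. So (1) gives, for all three values of $*$,
$$B(A)^{-1}\le \frac{J^*_g(q)}{J^*_g(p)}\le B(A),\qquad\text{where } B(A)=D(1)\,D\big(L(AD(1))\big).$$
In particular $J^s_g(q),J^u_g(q)\le AB(A)$, so the argument can be repeated from $q$.

Set $a_0=C$, $a_{j+1}=a_jB(a_j)$, and $C_1=\prod_{j=0}^{N-1}B(a_j)$. Following a path from $x$ given by Lemma 2, we obtain
$$C_1^{-1}\le \frac{J^*_g(y)}{J^*_g(x)}\le C_1\qquad\text{for all }y\in M\text{ and }*=s,c,u.\tag{4}$$

*Step 2: lower bounds on $E^s$ and $E^u$.* Suppose that pairs $(g_n,x_n)$ satisfy the hypothesis and that $J^s_{g_n}(x_n)\to0$. By (4),
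$$\sup_M J^s_{g_n}\to0\qquad\text{and}\qquad\sup_M J^u_{g_n}\le CC_1.$$
Choose points $p,q$ on different unstable leaves. Join $g_n^{-1}p$ to $g_n^{-1}q$ by a path as in Lemma 2, and apply $g_n$. The result is a path of $N$ legs from $p$ to $q$. Its unstable legs have length at most $CC_1$, and the lengths of its stable legs tend to zero.

Pass to a subsequence along which each of the $N$ legs has constant type and converges. The limit is a path from $p$ to $q$ whose stable legs all have length zero. Hence $q\in W^u(p)$, a contradiction.

So $J^s_g(x)$ has a uniform positive lower bound. By symmetry, so does $J^u_g(x)$. By (4), $J^s_g$ and $J^u_g$ are uniformly bounded above and away from zero on all of $M$.

*Step 3: the center.* Since $\int_M|\det Dg|=\operatorname{vol}(M)$ and $M$ is connected, there is a point $y$ with $|\det Dg(y)|=1$. The splitting is continuous and $M$ is compact. So the ratio of $|\det Dg|$ to $J^s_gJ^c_gJ^u_g$ lies between two positive constants independent of $g$. Step 2 therefore bounds $J^c_g(y)$ above and away from zero. By (4), such bounds hold at every point. ∎

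**Proposition 4.** *There is $C$ such that $Z(f)=\langle f\rangle K_C$.*

*Proof.* Let $b=\max\{1,\max J^u_f\}$, and fix $x\in M$. Given $g\in Z(f)$, the number $J^u_{f^ng}(x)$ tends to $0$ as $n\to-\infty$ and to $\infty$ as $n\to+\infty$. Let $n$ be the least integer for which it is at least $1$. Then $h=f^ng$ satisfies
$$1\le J^u_h(x)\le b.$$

If $J^s_h(x)\le1$, Proposition 3 applies to $h$ at $x$, with constant $b$. If $J^s_h(x)>1$, then
$$J^s_{h^{-1}}(hx)<1\qquad\text{and}\qquad J^u_{h^{-1}}(hx)\le1,$$
so Proposition 3 applies to $h^{-1}$ at $hx$, with the same constant. In both cases $h\in K_C$, with $C$ independent of $g$. ∎

A bounded set of diffeomorphisms need not be compact in the $C^1$ topology, so one more argument is needed. A *frame* at $x$ is a triple $e=(e^s,e^c,e^u)$ of nonzero vectors $e^*\in E^*(x)$. Let $P$ be the space of all frames. The group $Z(f)$ acts on $P$ by derivatives.

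**Proposition 5.** *The action of $Z(f)$ on $P$ is free, and each $K_C$ is compact in the $C^1$ topology.*

*Proof.* Let $e$ be a frame at $x$, and let $a\in\mathbb R$. Let $\gamma$ be the $\sigma$-leg leaving $x$ in the direction of $ae^\sigma$ with
$$\ell(\gamma)=|a|\,\|e^\sigma\|.$$
For $a=0$ take a leg of length zero. The function $\ell(\gamma_v|_{[0,t]})$ is continuous in $(v,t)$, strictly increasing in $t$, and unbounded by (3). So $\gamma$ exists, and its length depends continuously on $(a,e)$.

Define a frame $\Phi^\sigma_a(e)$ at the endpoint of $\gamma$ as follows. Its vector in $E^*$ has norm $\|e^*\|/\Delta^*(\gamma)$, and has the orientation obtained by continuing that of $e^*$ along $\gamma$. The map $(a,e)\mapsto\Phi^\sigma_a(e)$ is continuous.

For $g\in Z(f)$ we have
$$Dg\circ\Phi^\sigma_a=\Phi^\sigma_a\circ Dg.\tag{5}$$
Indeed, by (2) the leg associated with $a$ and $Dg(e)$ is $g\gamma$. The norms of the transported vectors agree by (1). Their orientations agree because $Dg$ is continuous along $\gamma$.

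For $w=(a_1,b_1,\dots,a_N,b_N)\in\mathbb R^{2N}$ put
$$\Phi_w=\Phi^u_{b_N}\circ\Phi^s_{a_N}\circ\cdots\circ\Phi^u_{b_1}\circ\Phi^s_{a_1}.$$
Fix a frame $e_0$ of unit vectors. After transport along $j$ legs of length at most $1$, its vectors have norm at least $D(1)^{-j}$. A further leg of length at most $1$ therefore corresponds to a parameter of modulus at most $D(1)^{j+1}$. By Lemma 2, every point of $M$ is the base point of $\Phi_w(e_0)$ for some $w$ in the compact cube
$$Q=[-D(1)^N,D(1)^N]^{2N}.$$
By (5),
$$Dg(\Phi_w(e_0))=\Phi_w(Dg(e_0)).\tag{6}$$
Thus $Dg(e_0)$ determines $g$. Since $e_0$ was an arbitrary unit frame, the action is free.

Now let $g_n\in K_C$. The frames $Dg_n(e_0)$ lie in a compact subset of $P$, so we may assume they converge to a frame $e_\infty$. By (6),
$$Dg_n(\Phi_w(e_0))\longrightarrow\Phi_w(e_\infty)\qquad\text{uniformly in }w\in Q.$$
The frames $\Phi_w(e_0)$, $w\in Q$, form a compact family of bases containing a basis at every point of $M$. Hence $g_n$ and $Dg_n$ converge uniformly, so $g_n$ converges in $C^1$ to a map $g$.

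The same argument applies to $g_n^{-1}$ along a further subsequence. So $g$ is a $C^1$ diffeomorphism. It commutes with $f$ and satisfies the inequalities defining $K_C$. ∎

## 4. The three alternatives

We use the following classical theorems of Bochner, Montgomery and Kuranishi [MZ, Chapter V].

**(L1)** A locally compact group acting continuously and effectively on a connected manifold by $C^1$ diffeomorphisms is a Lie group.

**(L2)** If a Lie group $G$ acts continuously on a manifold $M$ by $C^r$ diffeomorphisms, $1\le r\le\infty$, then the action map $G\times M\to M$ is $C^r$.

Write $G=Z(f)$. The set $K_2$ is a neighborhood of the identity in $G$, and it is compact by Proposition 5. So $G$ is a Lie group, and its action on $M$ is $C^1$.

Only finitely many iterates of $f$ lie in $K_2$. Hence the central subgroup $\langle f\rangle$ is discrete, and therefore closed. By Propositions 4 and 5, $G/\langle f\rangle$ is compact.

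For $\xi$ in the Lie algebra of $G$, let
$$X_\xi(x)=\frac{d}{dt}\Big|_{t=0}\exp(t\xi)(x).$$
This is a continuous vector field, depending linearly on $\xi$.

**Lemma 6.** *The field $X_\xi$ is tangent to $E^c$. If it vanishes at one point, then $\xi=0$.*

*Proof.* Write $X=X_\xi$ and $\psi^t=\exp(t\xi)$. Since $f$ commutes with $\psi^t$, we have $Df\,X=X\circ f$. The components of $X$ in $E^s$ and $E^u$ are thus invariant and bounded. They vanish, because $Df$ expands $E^u$ and $Df^{-1}$ expands $E^s$.

Suppose $X(x)=0$. Then $X(\psi^tx)=D\psi^tX(x)=0$ for all $t$, so $\psi^tx=x$. Let $\gamma$ be a $\sigma$-leg from $x$ to a point $y$. The legs $\psi^t\gamma$ leave $x$ in the same direction as $\gamma$, and their lengths vary continuously with $t$. For small $t$, the $C^1$ curve $t\mapsto\psi^ty$ therefore lies in a short arc of $W^\sigma(y)$ through $y$. Hence
$$X(y)\in E^\sigma(y)\cap E^c(y)=\{0\}.$$
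By accessibility $X\equiv0$. Then $\psi^t=\mathrm{id}$ for all $t$, so $\xi=0$. ∎

The lemma shows that $\xi\mapsto X_\xi(x)$ embeds the Lie algebra in the line $E^c(x)$. So $\dim G\le1$.

If $\dim G=0$, then $G/\langle f\rangle$ is discrete and compact, hence finite. This is case (a).

Suppose $\dim G=1$. Write the identity component as $G^0=\{\psi^t\}$. Its generator $X$ spans $E^c$ at every point. The subgroup $H=\langle f\rangle G^0$ is open. So $H/\langle f\rangle$ is an open subgroup of the compact group $G/\langle f\rangle$. It is therefore compact, and $H$ has finite index in $G$. There are two possibilities.

**Some $f^k$ with $k\geq1$ lies in $G^0$.** The powers of $f^k$ have unbounded derivatives, so $G^0$ is not compact. Thus $G^0\cong\mathbb R$. It has finite index in $H$, hence in $G$. Rescale time so that $f^k=\psi^1$. The flow preserves the splitting, its generator spans $E^c$, and its time-one map is $f^k$. So it is an Anosov flow, and we are in case (b).

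**The intersection $\langle f\rangle\cap G^0$ is trivial.** Then $G^0\to H/\langle f\rangle$ is a continuous open bijection. So $G^0$ is compact, and $H=\langle f\rangle\times S^1$.

Let $\widehat M$ be a component of the fourfold cover $S^s\times_M S^u$. The group $G$ acts on this fourfold cover by normalized derivatives. The circle $G^0$ and some iterate of $f$ preserve $\widehat M$.

Suppose $g\in G^0$ fixes a point of $\widehat M$ lying over $x$. Then $Dg(x)$ has positive eigenvalues on $E^s(x)$ and $E^u(x)$. They equal $1$ because $G^0$ is compact. Also $Dg\,X(x)=X(x)$. So $g$ fixes a frame, and $g=\mathrm{id}$ by Proposition 5.

The circle thus acts freely, and $\widehat M$ is a principal circle bundle over a closed surface $\Sigma$. The lifts of $E^s$ and $E^u$ are canonically oriented, and the circle preserves them with their orientations. They descend to transverse oriented line fields on $\Sigma$, so $\Sigma$ is a torus. The lifted iterate of $f$ induces a diffeomorphism of $\Sigma$ contracting one field and expanding the other. This is case (c).

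The three cases are distinguished by $G^0$, so they are mutually exclusive. Only the last sentence of Theorem A remains to be proved.

## 5. Smoothness

Assume that $f$ is $C^\infty$ and $\dim G=1$, and keep the notation $\psi^t$ and $X$. "Uniformly $C^\infty$" means that the derivatives of each order are bounded independently of the point. We use two standard results.

**(R1) Leaves and holonomies** ([HPS], [PSW]; see [DWX2, §2.1] and [Wa, §2] for the $C^r$ statements). The strong leaves of a $C^\infty$ partially hyperbolic diffeomorphism $f$ are uniformly $C^\infty$. Suppose also that $f$ has invariant foliations $W^{cs}$ and $W^{cu}$ tangent to $E^c\oplus E^s$ and $E^c\oplus E^u$, and that
$$\sup_{n\in\mathbb Z}\|Df^n|_{E^c}\|<\infty,$$
so that $f$ is $r$-bunched for every $r$. Then the leaves of $W^{cs}$, $W^{cu}$ and their intersection foliation $W^c$ are uniformly $C^\infty$. So are the local stable and unstable holonomies between center leaves.

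**(R2) Journé's theorem** [J]. Consider two continuous transverse foliations of complementary dimensions, with uniformly $C^\infty$ leaves. A continuous map that is uniformly $C^\infty$ along both is $C^\infty$. The resulting local bounds depend only on the given bounds and the transversality.

*Step 1: every $g\in G$ is uniformly $C^\infty$ along $W^s$ and $W^u$.* In arclength coordinates on stable leaves, each derivative of positive order of $f^n$ decays exponentially in $n$. The function $\log J^s_f$ is uniformly $C^\infty$ along these leaves. So the series for $\log\Delta^s(\gamma_v|_{[0,t]})$ can be differentiated term by term in $t$, to any order.

Affine length is therefore a uniformly $C^\infty$ coordinate on stable legs of bounded length, with derivative bounded away from zero. By (2), $g$ is linear in these coordinates, with bounded slope. Unstable leaves are treated in the same way.

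*Step 2: (R1) applies.* Since $Df^nX=X\circ f^n$ and $X$ vanishes nowhere, the center derivatives of all $f^n$ are uniformly bounded. Define
$$W^{cs}(x)=\bigcup_{t\in\mathbb R}\psi^t(W^s(x)).$$
The flow preserves $W^s$ and commutes with $f$, so these sets form an $f$-invariant partition of $M$.

To construct foliation charts, let $\eta_s^a$ and $\eta_u^b$ be local unit-speed flows along $W^s$ and $W^u$ near $x$. Consider
$$\Theta(t,a,b)=\psi^t\eta_s^a\eta_u^b(x),\qquad |t|,|a|,|b|<\delta.$$
For small $\delta$ and fixed $b$, this is a $C^1$ embedding of a plaque tangent to $E^c\oplus E^s$. It depends continuously on $b$.

Suppose the plaques with parameters $b$ and $b'$ meet. Since $f$ commutes with the flow and contracts stable legs, the forward orbits of $\eta_u^b(x)$ and $\eta_u^{b'}(x)$ stay within distance $O(\delta)$. Distinct points on a short unstable leg separate to a definite distance under forward iteration. So $b=b'$ if $\delta$ is small.

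Thus $\Theta$ is injective, and by invariance of domain it is a foliation chart for $W^{cs}$. The same construction gives $W^{cu}$. The leaves of $W^c$ are the orbits of $\psi$.

*Step 3: each $\psi^t$ is uniformly $C^\infty$ along $W^c$.* For $x,y\in M$ define a local map between center leaves by
$$H_{x,y}(\psi^\tau x)=\psi^\tau y\qquad(|\tau|\text{ small}).$$
If $\gamma$ is a short leg from $x$ to $y$, then $\psi^\tau\gamma$ is a short leg from $\psi^\tau x$ to $\psi^\tau y$. In that case $H_{x,y}$ is a local stable or unstable holonomy.

By Lemma 2, after subdividing legs, every $H_{x,y}$ is a composition of a bounded number of such holonomies. By (R1) it is $C^\infty$, with bounds independent of $x$ and $y$. Finally, $H_{x,\psi^tx}$ is the restriction of $\psi^t$ to the center leaf near $x$.

*Step 4: conclusion.* Apply (R2) to $\psi^t$, first to the pair $W^c,W^s$ inside the leaves of $W^{cs}$, and then to the pair $W^{cs},W^u$ in $M$. This shows that each $\psi^t$ is $C^\infty$. By (L2), the flow is $C^\infty$.

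Any $g\in G$ normalizes $G^0$, so $g(\psi^tx)=\psi^{ct}(gx)$ for some constant $c\neq0$. Hence $g$ is uniformly $C^\infty$ along $W^c$. Step 1 and the same two applications of (R2) show that $g$ is $C^\infty$. This completes the proof of Theorem A. ∎

## 6. Proofs of the corollaries

If a lift of an iterate of $f$ to a finite cover is accessible, then so is $f$. We use this without further comment.

### Proof of Corollary B

We use the following results, in which $\pi_1(M)$ is not virtually solvable. Such a 3-manifold group has exponential growth.

* Every chain transitive partially hyperbolic diffeomorphism of $M$ is a collapsed Anosov flow (Fenley–Potrie [FP3, Theorem A]). Volume-preserving diffeomorphisms of $M$ are chain transitive.
* If $M$ is hyperbolic, every partially hyperbolic diffeomorphism of $M$ is a collapsed Anosov flow, at least after passing to an iterate and a finite cover [FP2].
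* Every collapsed Anosov flow on $M$ is accessible (Feng–Ures [FU, Theorem 1.1]). When every point is nonwandering, this is due to Fenley and Potrie [FP1, Theorem A].

So $f$ is accessible under each of hypotheses 1–3, and Theorem A applies. Case (c) is impossible, since a circle bundle over $\mathbb T^2$ has solvable fundamental group. This gives the dichotomy. In case (b), $f^k$ is homotopic to the identity, which gives the last assertion.

Now suppose that $f$ is a discretized Anosov flow in case (b). The orbits of its defining topological flow are tangent to $E^c$ [BFFP, Proposition G.1]. The bundle $E^c$ is spanned by the smooth field $X$, so it is uniquely integrable. Hence $f$ preserves every orbit of $\psi$.

Let $x$ lie on a non-closed orbit, and write $f(x)=\psi^\tau(x)$. Then $\psi^1(x)=f^k(x)=\psi^{k\tau}(x)$, so $\tau=1/k$. Such points are dense, because an Anosov flow has only countably many closed orbits. Thus $f=\psi^{1/k}$, and we rescale time. ∎

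### Proof of Corollary C

If $\pi_1(M)$ is not virtually solvable, then $f$ is accessible, as above.

Otherwise, lift an iterate of $f$ to a finite cover with solvable fundamental group. By Hammerlindl–Shi [HS, Corollary 1.5], the lift is accessible, or is Anosov, or has a torus tangent to $E^s\oplus E^u$. The last possibility is excluded by hypothesis. So $f$ is accessible or Anosov.

If $f$ is accessible, apply Theorem A. In case (a), $\langle f\rangle\subset Z^\infty(f)\subset Z(f)$, so $Z^\infty(f)$ is virtually $\mathbb Z$. In cases (b) and (c), $Z^\infty(f)=Z(f)$.

If $f$ is Anosov, the Franks–Newhouse theorem [F, N] shows that $M=\mathbb T^3$ and that $f$ is homotopic to a hyperbolic automorphism $A$. By [GSXZ], either $Z^\infty(f)$ is virtually trivial or $f$ is smoothly conjugate to $A$.

Finally, suppose $f$ is smoothly conjugate to a hyperbolic automorphism $A$. Partial hyperbolicity implies that $A$ has three real eigenvalues. Its characteristic polynomial is irreducible, since it is a cubic without the roots $\pm1$. Diffeomorphisms commuting with $A$ are affine, with finitely many possible translation parts. By Dirichlet's unit theorem, the centralizer is virtually $\mathbb Z^2$. ∎

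### Proof of Corollary D

Work in the space of $C^\infty$ partially hyperbolic diffeomorphisms of $M$. For one-dimensional center, accessibility is open [D] and dense [BHHTU]. Let $\mathcal A$ be the set of accessible maps, and let $\mathcal N\subset\mathcal A$ consist of those in case (b) or (c).

Let $\mathcal H$ be the open set of maps having a periodic point whose center multiplier has modulus different from $1$. A map in $\mathcal N$ preserves a nowhere vanishing center vector field, so $\mathcal N\cap\mathcal H=\emptyset$.

We claim that $\mathcal N\subset\overline{\mathcal H}$. Let $f\in\mathcal N$. Some iterate $f^m$ preserves a closed orbit $O$ of $\psi$. In case (b), take any closed orbit of the Anosov flow. In case (c), project to $M$ the fiber over a periodic point of the Anosov map.

Since $f^m$ commutes with the flow, it agrees on $O$ with some $\psi^\tau$. Hence $(\psi^tf)^m=\psi^{\tau+mt}$ on $O$, and this map of $O$ has finite order for arbitrarily small values of $t$. For those $t$, the map $\psi^tf$ has a periodic point. A further $C^\infty$-small perturbation near that point moves the modulus of its center multiplier away from $1$. As the flow is smooth, $\psi^tf\to f$ in $C^\infty$ when $t\to0$. This proves the claim.

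So $\mathcal N$ lies in the boundary $\partial\mathcal H$, which is closed and nowhere dense. The set $\mathcal A\setminus\partial\mathcal H$ is open and dense, and all its elements are in case (a). ∎

## References

[AVW] A. Avila, M. Viana, A. Wilkinson, *Absolute continuity, Lyapunov exponents and rigidity I: geodesic flows*, J. Eur. Math. Soc. 17 (2015).

[BFFP] T. Barthelmé, S. Fenley, S. Frankel, R. Potrie, *Partially hyperbolic diffeomorphisms homotopic to the identity in dimension 3*, arXiv:1908.06227 (numbering as cited in [BG]).

[BFP] T. Barthelmé, S. Fenley, R. Potrie, *Collapsed Anosov flows and self orbit equivalences*, Comment. Math. Helv. 98 (2023).

[BG] T. Barthelmé, A. Gogolev, *Centralizers of partially hyperbolic diffeomorphisms in dimension 3*, Discrete Contin. Dyn. Syst. 41 (2021), 4477–4484; arXiv:1911.05532.

[BGHP] C. Bonatti, A. Gogolev, A. Hammerlindl, R. Potrie, *Anomalous partially hyperbolic diffeomorphisms III: abundance and incoherence*, Geom. Topol. 24 (2020), 1751–1790.

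[BGP] C. Bonatti, A. Gogolev, R. Potrie, *Anomalous partially hyperbolic diffeomorphisms II: stably ergodic examples*, Invent. Math. 206 (2016).

[BHHTU] K. Burns, F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Talitskaya, R. Ures, *Density of accessibility for partially hyperbolic diffeomorphisms with one-dimensional center*, Discrete Contin. Dyn. Syst. 22 (2008).

[D] P. Didier, *Stability of accessibility*, Ergodic Theory Dynam. Systems 23 (2003).

[DWX1] D. Damjanović, A. Wilkinson, D. Xu, *Pathology and asymmetry: centralizer rigidity for partially hyperbolic diffeomorphisms*, Duke Math. J. 170 (2021); arXiv:1902.05201.

[DWX2] D. Damjanović, A. Wilkinson, D. Xu, *Transitive centralizer and fibered partially hyperbolic systems*, arXiv:2303.17739.

[F] J. Franks, *Anosov diffeomorphisms*, Proc. Sympos. Pure Math. 14 (1970).

[FP1] S. Fenley, R. Potrie, *Accessibility and ergodicity for collapsed Anosov flows*, arXiv:2103.14630.

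[FP2] S. Fenley, R. Potrie, *Partial hyperbolicity and pseudo-Anosov dynamics*, Geom. Funct. Anal. 34 (2024).

[FP3] S. Fenley, R. Potrie, *Partially hyperbolic diffeomorphisms, ergodicity, and transverse foliations in dimension 3*, arXiv:2510.15176.

[FU] Z. Feng, R. Ures, *Accessibility of collapsed Anosov flows*, arXiv:2611.06210.

[GSXZ] S. Gan, Y. Shi, D. Xu, J. Zhang, *Centralizers of derived-from-Anosov systems on $\mathbb T^3$: rigidity versus triviality*, arXiv:2006.00450.

[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.

[HS] A. Hammerlindl, Y. Shi, *Accessibility of derived-from-Anosov systems*, Trans. Amer. Math. Soc. 374 (2021), 2949–2966.

[J] J.-L. Journé, *A regularity lemma for functions of several variables*, Rev. Mat. Iberoamericana 4 (1988).

[KK] A. Katok, A. Kononenko, *Cocycles' stability for partially hyperbolic systems*, Math. Res. Lett. 3 (1996).

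[KL] A. Katok, J. Lewis, *Local rigidity for certain groups of toral automorphisms*, Israel J. Math. 75 (1991).

[MZ] D. Montgomery, L. Zippin, *Topological Transformation Groups*, Interscience, 1955.

[N] S. Newhouse, *On codimension one Anosov diffeomorphisms*, Amer. J. Math. 92 (1970).

[PSW] C. Pugh, M. Shub, A. Wilkinson, *Hölder foliations*, Duke Math. J. 86 (1997).

[Wa] Z. W. Wang, *Local centralizer rigidity near elements of the Weyl chamber flow*, arXiv:2309.07282.

[Wi] A. Wilkinson, *The cohomological equation for partially hyperbolic diffeomorphisms*, Astérisque 358 (2013).
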